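\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs}
\usepackage[a4paper,margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\newcommand{\Qp}{\mathbb Q_p}\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\BF}{\mathbb F}\newcommand{\BG}{\mathbb G}\newcommand{\BH}{\mathbb H}
\newcommand{\sG}{\mathscr G}\newcommand{\sC}{\mathscr C}
\newcommand{\CO}{\mathcal O}\newcommand{\CB}{\mathcal B}\newcommand{\CF}{\mathcal F}
\newcommand{\CD}{\mathcal D}\newcommand{\CH}{\mathcal H}\newcommand{\CP}{\mathcal P}
\newcommand{\fX}{\mathfrak X}\newcommand{\fY}{\mathfrak Y}
\newcommand{\wh}{\widehat}\newcommand{\wotimes}{\widehat\otimes}
\newcommand{\et}{\mathrm{\acute et}}\newcommand{\pet}{\mathrm{p\acute et}}
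\newcommand{\LL}{\mathrm{LL}}\newcommand{\JL}{\mathrm{JL}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Fil}{\mathrm{Fil}}\newcommand{\ob}{\mathrm{ob}}\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Map}{Map}

\title[Cohomology of the first Drinfeld covering]{Factorization of the $p$-adic cohomology of the first Drinfeld covering over an arbitrary $p$-adic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every finite extension $F$ of $\Qp$, we determine the finite-dimensional Galois representations contained in the $p$-adic \'etale cohomology of the first covering of Drinfeld's half-plane over $F$. Their multiplicity spaces define a purely local, exact and fully faithful functor to unitary Banach representations of $\GL_2(F)$. It is compatible with the classical local Langlands correspondence, and for $F=\Qp$ it is the $p$-adic one. Around each irreducible representation the cohomology factorizes over a deformation ring which is a free noncommutative power series algebra.

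\medskip\noindent\textsc{R\'esum\'e.}
Pour toute extension finie $F$ de $\Qp$, on d\'etermine les repr\'esentations galoisiennes de dimension finie contenues dans la cohomologie \'etale $p$-adique du premier rev\^etement de Drinfeld. Leurs multiplicit\'es d\'efinissent un foncteur exact et pleinement fid\`ele vers les repr\'esentations de Banach unitaires de $\GL_2(F)$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $p$ be a prime, $F$ an extension of $\Qp$ of finite degree $d$, $\sG_F$ its absolute Galois group, $G=\GL_2(F)$ and $\check G=D^\times$, where $D$ is the quaternion division algebra over $F$. Let $C$ be the completion of $\overline F$, and let $L$ be a large finite extension of $\Qp$. We write $\{Y^n\}_{n\geqslant0}$ for Drinfeld's tower over the half-plane $\Omega=\mathbb P^1_F\setminus\mathbb P^1(F)$, divided by a central uniformizer.

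For $F=\Qp$, Colmez, Dospinescu and Nizio{\l} \cite{CDN1} found the irreducible representations $V$ of $\sG_F$ which occur in $H^1_\et(Y^n_C,L(1))$. They showed that the multiplicity of $V$ is dual to the representation $\Pi(V)$ given by the $p$-adic Langlands correspondence. They then factorized the cohomology over Kisin rings \cite{CDN2}, and Vanhaecke \cite{Van1,Van2} extended both results to nontrivial coefficients. All these proofs use the correspondence for $\GL_2(\Qp)$.

For $F\ne\Qp$ no such correspondence is available. The known candidates are global \cite{CEGGPS}, and it is not known whether they depend only on $V$ (see \cite{BHHKMSS} for the situation modulo $p$). The introduction of \cite{CDN1} suggests taking the multiplicity of $V$ in the tower as a substitute for $\Pi(V)$. One must then know which $V$ occur, and whether the multiplicity remembers $V$. The pro-\'etale cohomology is computed in \cite{CDN1} for all $F$, the arithmetic cohomology modulo $p$ has a finitely presented dual \cite{CDN2}, and the representations coming from Shimura curves occur by $p$-adic uniformization (see \cite{QS} for their locally analytic theory). To our knowledge, both questions were open for every $F\neq\Qp$.

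We answer them for the first covering, for all $F$ and all $p$. Two phenomena appear when $F\ne\Qp$.
\begin{itemize}
\item Besides the expected representations of dimension $2$, the cohomology contains irreducible representations of every even dimension.
\item Kisin rings have to be replaced by noncommutative rings.
\end{itemize}

\subsection{Statement of the results}
Let $M$ be a cuspidal type, with associated smooth representations $\LL_M$ of $G$ and $\JL_M$ of $\check G$. For $n$ at least the level of $M$, put
$$H_M=\Hom_{\check G}\big(\JL_M,H^1_\et(Y^n_C,L(1))\big).$$
Let $\sC_M$ be the category of de Rham $L$-representations $V$ of $\sG_F$ with Hodge--Tate weights in $\{0,1\}$ such that $D_{\rm pst}(V(-1))=M\otimes_LU_V$ for some $L$-vector space $U_V$.

\begin{theo}\label{thm:A}
Suppose that $M$ has level $1$, that is, $\LL_M$ has depth zero.
\begin{enumerate}
\item A finite-dimensional $L$-representation $V$ of $\sG_F$ embeds in $H_M$ if and only if $V\in\sC_M$.
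\item For $V\in\sC_M$ one has $\Hom_{\sG_F}(V,H_M)=\Pi(V)'$, where $\Pi(V)$ is a unitary Banach representation of $G$. The functor $V\mapsto\Pi(V)$ is exact and fully faithful.
\item The smooth vectors of $\Pi(V)$ are dense, and they form the representation $\LL_M\otimes_LU_V$.
\end{enumerate}
\end{theo}

We comment on the statement.
\begin{itemize}
\item The rest of $H^1_\et(Y^1_C,L(1))$ consists of twists of the cohomology of $\Omega_C$, on which $\sG_F$ acts by characters. So (1) describes the whole first covering.
\item The objects of $\sC_M$ of dimension $2$ with weights $(0,1)$ at each embedding are parametrized by $(\mathbb P^1)^d$. We obtain, by a local construction, pairwise non-isomorphic unitary completions of $\LL_M$ indexed by these Hodge filtrations. For $F=\Qp$ they are those of the $p$-adic Langlands correspondence, by \cite[Th.~0.2]{CDN1}.
\item We do not claim that $\Pi(V)$ is admissible. For $F\neq\Qp$ this should not be expected, in view of \cite[Th.~0.4]{CDN2}.
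\end{itemize}

Let $V\in\sC_M$ be absolutely irreducible of dimension $2m$, and let $d_\sigma$ be the multiplicity of the weight $0$ at $\sigma\colon F\to L$. Let $H_M[V^\infty]$ be the union of the finite-dimensional subrepresentations of $H_M$ whose Jordan--H\"older factors are all isomorphic to $V$. Let $\rho_V$ be the universal noncommutative deformation of $V$ in $\sC_M$, over the ring $(R_V,\mathfrak m)$ (see \S\ref{ss:nc}), and put $\Pi(\rho_V)^\sharp=\varinjlim_j\Pi(\rho_V/\mathfrak m^j)'$.

\begin{theo}\label{thm:B}
Suppose that $M$ has level $1$. There is an isomorphism of $L[G\times\sG_F]$-modules
$$H_M[V^\infty]\cong\rho_V\otimes_{R_V}\Pi(\rho_V)^\sharp .$$
The ring $R_V$ is the free power series algebra $L\langle\!\langle T_1,\dots,T_e\rangle\!\rangle$, where $e=1-m^2+\sum_\sigma d_\sigma(2m-d_\sigma)$. As an $R_V$-module, $\Pi(\rho_V)^\sharp\cong\check R_V\otimes_L\Pi(V)'$, where $\check R_V$ is the continuous dual of $R_V$.
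\end{theo}

If $V$ has dimension $2$ and regular weights, then $e=d$, and the completed Kisin ring of type $M$ at $V$ is the abelianization of $R_V$. The two rings coincide only for $F=\Qp$, where Theorem \ref{thm:B} is the infinitesimal form of the factorization of \cite{CDN2}.

One implication in Theorem \ref{thm:A}\,(1) holds for the whole tower. Fix a torsion-free cocompact discrete subgroup $\Gamma$ of $G/\varpi^{\mathbb Z}$. It is free of finite rank, and $\Gamma\backslash Y^n$ is a projective curve.

\begin{theo}\label{thm:C}
Let $M$ be a cuspidal type of any level $n$. Every finite-dimensional subrepresentation $V$ of $H_M$ belongs to $\sC_M$. Moreover $V\otimes\JL_M$ embeds in $H^1_\et(\Gamma\backslash Y^n_C,r^*(1))$ for some finite-dimensional unitary $L$-representation $r$ of $\Gamma$.
\end{theo}

We expect Theorems \ref{thm:A} and \ref{thm:B} to hold in every level, but we do not prove this: our argument needs the explicit geometry of the first covering.

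\subsection{Notation}
Let $\varpi$ be a uniformizer of $F$ and $\BF_q$, $q=p^f$, its residue field. The cyclotomic character has Hodge--Tate weight $1$. A prime denotes the continuous dual, which for a smooth representation is the full dual.

\subsubsection{Cuspidal types}
We follow the normalizations of \cite{CDN1,CDN2}. A \emph{cuspidal type} is an $L$-$(\varphi,N,\sG_F)$-module $M$ of rank $2$ and slope $1/2$, with absolutely irreducible Weil--Deligne representation, such that $\varpi$ acts trivially on $\JL_M$. Its \emph{level} is the least $n$ such that $1+\varpi_D^n\CO_D$ acts trivially on $\JL_M$. We assume that $L$ contains the conjugates of $F$, and that $\JL_M$ and a finite-dimensional representation which compactly induces $\LL_M$ are defined over $L$. Then $M_{\rm dR}=(\overline F\otimes_{\Qp^{\rm nr}}M)^{\sG_F}=\bigoplus_\sigma M_\sigma$ with $\dim_LM_\sigma=2$.

By \cite{CF}, $\sC_M$ is equivalent to the category of vector spaces $U$ with subspaces $\Fil_\sigma\subset M_\sigma\otimes U$ such that
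\begin{equation}\label{eq:wa}
\sum_\sigma\dim\big(\Fil_\sigma\cap(M_\sigma\otimes U_1)\big)\leqslant d\,\dim U_1\qquad\text{for all }U_1\subset U,
\end{equation}
with equality for $U_1=U$. It is stable under subquotients.

\subsubsection{Cohomology of the tower}
For a $\Qp[\check G]$-module $Z$ put $Z[M]=\Hom_{\check G}(\JL_M,L\otimes Z)$. Let $X(M)=(B_{\rm cris}^+\otimes M)^{\varphi=p}$ and $H_M^{\pet}=H^1_\pet(Y^n_C,\Qp(1))[M]$. We use the following results of \cite[Th.~0.4, Th.~0.8, Prop.~2.12]{CDN1}, which hold for every $F$ and are compatible with all the actions.
\begin{itemize}
\item[(R1)] $H^1_{\rm HK}(Y^n_C)[M]\cong(\breve{\mathbb Q}_p\otimes M)\wotimes\LL_M'$.
\item[(R2)] The Fr\'echet space $H_M^\pet$ is the fibre product of $X(M)\wotimes\LL_M'$ and $\Omega^1(Y^n_C)[M]$ over $H^1_{\rm dR}(Y_C^n)[M]=(C\otimes_FM_{\rm dR})\wotimes\LL_M'$.
\item[(R3)] $H_M$ is the space of vectors of $H_M^\pet$ with bounded $G$-orbit.
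\end{itemize}
Put $S(V)=\Hom_{L[\sG_F]}(V,H_M)$. The kernel of $H^\pet_M\to X(M)\wotimes\LL_M'$ is $\CO(Y^n_C)[M]$, and bounded functions on $Y_C^n$ are locally constant \cite[Rem.~A.2]{CDN1}. For $V\in\sC_M$ we have $\Hom_{\sG_F}(V,X(M))=U_V^*$, so we obtain an injection
\begin{equation}\label{eq:inj}
S(V)\hookrightarrow U_V^*\otimes\LL_M' .
\end{equation}

\subsection{Plan of the article}
\begin{itemize}
\item In Section 2 we identify maps from $V$ to the cohomology with torsors under the Tate module of a $p$-divisible group, on a semistable model. Such torsors are plentiful on the special fibre, and the problem is to lift them. At each vertex of the tree, the space of obstructions has $d$ times the rank of the space of torsors. We show that the obstruction map is nevertheless surjective (Proposition \ref{prop:surj}). The closest earlier argument is due to Pan \cite{Pan}, who proved a surjectivity statement of this kind for $F=\Qp$ and odd $p$ by an explicit computation with Hecke operators modulo $p$.
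\item In Section 3 we first prove Theorem \ref{thm:C}, by showing that $\Gamma$-finite vectors are dense in $S(V)$. We then combine the two parts to prove Theorems \ref{thm:A} and \ref{thm:B}.
\end{itemize}

\section{Torsors on the first covering}

Let $\Sigma_C$ be a connected component of $Y^1_C$. In \S\ref{ss:curve} we define a finite extension $K/F$, a semistable model $\fX$ of $\Sigma_C$ over $\CO_K$, and a group $\BH\supset\sG_K$ acting on $\Sigma_C$, with finite quotient $A=\BH/\sG_K$. The components of the special fibre are indexed by the vertices $v$ of the tree, and $\wh J_v$ denotes the formal group of the Jacobian $J_v$ of the component $v$. The aim of this section is the following result.

\begin{theo}\label{thm:seq}
Let $\CB$ be an adapted $p$-divisible group over $\CO_K$ (Definition \ref{def:ad}), with special fibre $B$, and let $W=V_p(\CB^\vee)$. There is an $\SL_2(F)$-equivariant exact sequence, functorial in $\CB$,
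$$0\to\Hom_{\BH}\big(W,H^1_\et(\Sigma_C,\Qp(1))\big)\to\Big(\prod_v\Hom(\wh J_v,B)\Big)^A[\tfrac1p]\to\big(\Lie\CB\otimes_{\CO_K}H^1(\fX,\CO)\big)^A[\tfrac1p]\to0 .$$
\end{theo}

Each term is obtained by inverting $p$ in a profinite $\Zp$-module, and the maps are continuous.

\subsection{The curve and its reduction}
\subsubsection{The semistable model}\label{ss:curve}
This model is due to Teitelbaum \cite{Tei}; see also \cite{Wang,Pan}. We recall it in order to normalize the rational structure.

Let $\BG=\sG_F\times\check G/\varpi^{\mathbb Z}(1+\varpi_D\CO_D)$. The set $\pi_0(Y^1_C)$ is a torsor under $F^\times/\varpi^{2\mathbb Z}(1+\varpi\CO_F)$, on which the three groups act through the determinant, the reduced norm and reciprocity \cite{CDN2}. Hence $\Sigma_C$ is stable under $\SL_2(F)$, and it is a Galois covering of $\Omega_C$ with group $\mu=\ker(\BF_{q^2}^\times\to\BF_q^\times)$. The \emph{cuspidal part} of a $\Zp[\mu]$-module is the complement of its $\mu$-invariants.

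Let $\BG^0\subset\BG$ be the stabilizer of $\Sigma_C$, and let $F_2/F$ be the unramified quadratic extension, with residue field $k=\BF_{q^2}$. The group $\sG_{F_2}$ acts on $\pi_0$ by a character with values in $\BF_q^\times$, and every such character is a norm. So the graph of some character $\eta\colon\sG_{F_2}\to\BF_{q^2}^\times$ lies in $\BG^0$. Together with $\mu$ it generates an open subgroup $\BH\cong\sG_{F_2}\times\mu$ of $\BG^0$. The graph descends $\Sigma_C$ to an $\SL_2(F)$-equivariant $\mu$-torsor $\Sigma$ over $\Omega_{F_2}$.

A $\mu$-torsor on $\Omega_C$ is determined by its residues on the annuli lying over the edges of the tree. Orient the edges from even to odd vertices. By equivariance the residues of $\Sigma$ are all equal, and by connectedness their common value is a generator. So over the open star of the standard vertex, $\Sigma$ has an equation $y^{q+1}=\epsilon(z^q-z)$ with $\epsilon\in F_2^\times$. Multiplying $\eta$ by a character with values in $\mu$, we arrange that $\epsilon$ is a Teichm\"uller representative with $\epsilon^{q-1}=-1$ in $k$. Put
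$$K=F_2(\pi),\quad \pi^{q+1}=-\epsilon^2\varpi,\qquad A={\rm Gal}(K/F_2)\times\mu .$$
A comparison on the annulus $|\varpi|<|z|<1$ shows that $\Sigma_K$ has the same equation over the neighbouring star, in the coordinate $z/\varpi$. Let $\fX$ be the normalization in $\Sigma_K$ of the standard formal model of $\Omega$.

Fix an end $\infty$ of the tree, so that each vertex has one parent and $q$ children. Let $N\subset\SL_2(F)$ be the corresponding unipotent group, and $N_v$ the stabilizer of $v$ in $N$. The equations give the following description.
\begin{itemize}
\item The special fibre is a tree of smooth projective curves $C_v\colon y^{q+1}=\epsilon(z^q-z)$ over $k$. The curve $C_v$ meets its parent at $z=\infty$, and its children at the $q$ points where $y=0$. The group $N_v$ acts on it through all the translations $(z,y)\mapsto(z+b,y)$, $b\in\BF_q$.
\item The completed local ring at the node $e$ is $\wh\CO_e=\CO_K[[t,t']]/(tt'-\pi)$.
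\item The group $A$ acts on $C_v$ by $y\mapsto\chi_vy$, where the character $\chi_v\in\{\chi_0,\chi_1\}$ depends only on the parity of $v$. It acts on $\pi$ by $\chi_0\chi_1$, and $(\chi_0,\chi_1)\colon A\to\mu_{q+1}^2$ is an isomorphism.
\end{itemize}
Putting $x=-\epsilon z$ identifies $C_v$ with the Hermitian curve $y^{q+1}=x^q+x$. Therefore the Frobenius endomorphism of $J_v$ over $k$ is $-q$.

\begin{defi}\label{def:ad}
A $p$-divisible group $\CB$ over $\CO_K$ with a semilinear action of $A$ is \emph{adapted} if its special fibre $B$ satisfies:
\begin{itemize}
\item[(a)] the Frobenius endomorphism of $B$ over $k$ is $-q$;
\item[(b)] every character of $A$ in the Dieudonn\'e module of $B$ is a nontrivial power of $\chi_0$ or of $\chi_1$.
\end{itemize}
\end{defi}
By (a), $B$ is connected, and we also view $B$ and $\CB$ as formal groups. The action of $A$ makes $V_p(\CB^\vee)$ a representation of $\BH$.

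\subsubsection{The Jacobian of a component}
For a nonzero differential form and a local parameter $t$, we write $\ord\omega=o$ if $\omega=(ct^o+\cdots)\,dt/t$ with $c\neq0$. At the point $\infty$ of $C_v$, the function $s=y/z$ is a local parameter, $y$ and $z$ have poles of orders $q$ and $q+1$, and $dy$ vanishes to order $q^2-q-2$. In particular
\begin{equation}\label{eq:ord}
\ord_\infty(y^i\,dy/y)=q^2-1-qi .
\end{equation}
Let $\alpha\in\wh J_v(sk[[s]])$ be the expansion of the Abel--Jacobi map based at $\infty$.

\begin{lemm}\label{lem:jets}
If $B$ satisfies {\rm(a)}, the map $\Hom(\wh J_v,B)\to B(sk[s]/s^{q+1})$, $h\mapsto h\circ\alpha$, is surjective.
\end{lemm}
\begin{proof}
We use Cartier theory \cite{Zink}. Every curve $\gamma(s)$ in a formal group over $k$ is uniquely a sum $\sum_{p\nmid i}\gamma_i(s^i)$, where the $\gamma_i$ are $p$-typical, that is, lie in the covariant Dieudonn\'e module. Let $\mathbf D$ be this module for $\wh J_v$, with its operators $\mathbf F$ and $\mathbf V$. It suffices to show that the $h(\alpha_i)$, for $i<q$ prime to $p$, can be prescribed arbitrarily.

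The automorphisms $(z,y)\mapsto(\zeta^{q+1}z,\zeta y)$ give an action of $k^\times$ on $C_v$, which we parametrize so that $c\in k^\times$ multiplies $s$ by $c$. The forms $z^ay^b\,dy$ with $a+b\leqslant q-2$ are an eigenbasis of the regular forms. Their orders at $\infty$ are the integers
\begin{equation}\label{eq:digits}
o=o_1q+o_0,\qquad 0\leqslant o_1<o_0\leqslant q-1 .
\end{equation}
So the characters of $\Lie J_v=\mathbf D/\mathbf V\mathbf D$ are the $c^o$ with $o$ as in \eqref{eq:digits}. The other characters of $\mathbf D$ are their inverses, for which $o_1>o_0$. Thus $\mathbf D$ is a sum of eigenlines with distinct characters.

Fix $i<q$ prime to $p$. The element $\alpha_i$ has character $c^i$. It is not in $\mathbf V\mathbf D$, because some regular form has order $i$. For $0\leqslant j<f$ the integer $ip^j$ is of the form \eqref{eq:digits}, since $o_1<p^j\leqslant o_0$. Moreover $u\notin\mathbf V\mathbf D$ implies $\mathbf Fu\notin p\mathbf D$. By induction, $\mathbf F^j\alpha_i$ generates its eigenline for $0\leqslant j\leqslant f$. Since Frobenius is $-q$, we have $\mathbf V^f=-\mathbf F^f$, so the $\mathbf V^j\alpha_i$ with $0\leqslant j<f$ also generate their eigenlines.

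The exponents $ip^j$, for $i<q$ prime to $p$ and $j\in\mathbb Z/2f$, are distinct modulo $q^2-1$: their cyclic words of $2f$ digits have a unique maximal run of at least $f$ zeros. Hence the $\alpha_i$ generate a direct factor of $\mathbf D$ whose only relations are $(\mathbf F^f+\mathbf V^f)\alpha_i=0$. By (a), every element of the Dieudonn\'e module of $B$ satisfies this relation.
\end{proof}

\subsection{The obstruction map}
Fix an adapted group $\CB$.

\subsubsection{Definition}
A $T_p\CB$-torsor is a compatible system of flat $\CB[p^j]$-torsors. A point $\gamma$ of $\CB$ defines the Kummer torsor $\delta(\gamma)$ of its division points. Let $R$ be an $\CO_K/\pi^j$-algebra and $I\subset R$ a nilpotent ideal. Every $T_p\CB$-torsor over $R/I$ lifts to $R$, because the transition maps between the classifying stacks of the $\CB[p^j]$ are smooth. By Serre--Tate theory (cf.\ \cite{Katz}), a lift has no automorphisms, and $\CB(I)$ acts simply transitively on the lifts by adding Kummer torsors.

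For $n\geqslant1$ let $\CF^n$ be the Zariski sheaf $\CB(\pi^n\CO_\fX)$, so that $\CF^n/\CF^{n+1}=\pi^n\Lie B\otimes\CO_{\fX_k}$. Put
$$\CH=\prod_v\Hom(\wh J_v,B),\qquad\CD=H^1(\fX,\CF^1).$$
Let $\fX_m\subset\fX$ be the complement of the components at distance $>m$ from a base vertex. By d\'evissage, $H^1(\fX_m,\CF^1/\CF^n)$ is finite, and a section of $\CF^1/\CF^n$ on $\fX_{m+n}$ is constant on $\fX_m$. Therefore $\CD=\varprojlim_{m,n}H^1(\fX_m,\CF^1/\CF^n)$ is profinite. For $n$ large the logarithm identifies $\CF^n$ with $\pi^n\Lie\CB\otimes\CO_\fX$, so
\begin{equation}\label{eq:log}
\CD[\tfrac1p]=\Lie\CB\otimes_{\CO_K}H^1(\fX,\CO)[\tfrac1p].
\end{equation}

The Abel--Jacobi map pulls the isogenies $p^j$ of $J_v$ back to a $T_p\wh J_v$-torsor on $C_v$. This torsor does not depend on the rational base point, since $q+1$ kills $J_v(k)$. For $h=(h_v)\in\CH$, push it out by $h_v$. A $T_pB$-torsor over $k$ is uniquely trivial, so these torsors glue to a torsor $\CP_h$ on $\fX_k$. The local lifts of $\CP_h$ to $\fX$ form an $\CF^1$-torsor, whose class we call $\ob(h)$. The map
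$$\ob\colon\CH\to\CD$$
is a continuous homomorphism, equivariant for $\SL_2(F)\times A$. It vanishes at $h$ if and only if $\CP_h$ lifts to $\fX$.

\subsubsection{Local description}
A \emph{branch} at $v$ is a pair $b=(v,e)$, where $e$ is a node on $C_v$. If $t$ is the parameter on $C_v$ at $e$, let $\CO_b$ be the $\pi$-adic completion of $\CO_K((t))$. Let $\mathfrak U_v\subset\fX$ be the affine open supported on $C_v$ minus its nodes. Regluing the trivial torsor along $b$ defines a homomorphism $\iota_b\colon\CB(\pi\CO_b)\to\CD$. Formal patching, which reduces by d\'evissage to the case of $\CO_{\fX_k}$, gives the following properties.
\begin{itemize}
\item[(P1)] An $\CF^1$-torsor trivialized on all $\mathfrak U_v$ and all $\wh\CO_e$ has class $\sum_b\iota_b(\gamma_b)$, where $\gamma_b$ is the difference of the two trivializations on $\CO_b$. In particular the images of the $\iota_b$ generate a dense subgroup of $\CD$.
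\item[(P2)] For $\gamma\in\CF^1(\mathfrak U_v)$, the sum of the $\iota_b(\gamma)$ over the branches at $v$ is $0$.
\item[(P3)] For $\gamma\in\CB(\pi\wh\CO_e)$ and $b,b'$ the two branches through $e$, one has $\iota_b(\gamma)+\iota_{b'}(\gamma)=0$.
\end{itemize}
Choose coordinates on $\CB$. For $a\in\Lie B$ and a function $u$ divisible by $\pi$, let $[ua]$ be the point with coordinates $u\tilde a$, where $\tilde a$ is a lift of $a$.

\begin{lemm}\label{lem:local}
Let $v'$ be a child of $v$, let $b$ be the branch at $v$ leading to $v'$, and let $a\in\Lie B$ and $1\leqslant i\leqslant q$. There is $h\in\CH$ such that
$$\ob(h)=\iota_b(\gamma)+\sum_{b'}\iota_{b'}(\gamma_{b'}),\qquad\gamma\equiv[\pi^iy^{-i}a]\pmod{\pi^{i+1}},$$
where $b'$ runs over branches at $v'$ and at children of $v'$.
\end{lemm}
\begin{proof}
At the node $e$ joining $v$ and $v'$, take $t=y$ and $t'=\pi/y$. By Lemma \ref{lem:jets} there is $h$, supported at $v'$, with $h\circ\alpha=at'^i+O(t'^{i+1})$. Lift this curve to $\gamma\in\CB(t'^i\CO_K[[t']])$. Then $\delta(\gamma)$ lifts $\CP_h$ over $\wh\CO_e$. Away from $C_{v'}$ take the trivial lift, and choose any lifts on $\mathfrak U_{v'}$ and at the other nodes of $C_{v'}$. On $\CO_b$ the two lifts differ by $\gamma(\pi/y)$. Apply (P1), replacing $h$ by $-h$ if necessary.
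\end{proof}

\subsubsection{Surjectivity}

\begin{prop}\label{prop:surj}
The map $\ob\colon\CH^A\to\CD^A$ is surjective.
\end{prop}
\begin{proof}
Suppose not. The groups are profinite and $A$ has order prime to $p$. So there is a nonzero continuous $A$-invariant character $\xi\colon\CD\to\Qp/\Zp$ which kills $\ob(\CH)$. Put $\xi_b=\xi\circ\iota_b$. Let $n_v$ be the largest $n\geqslant1$ such that $\xi_b$ is nonzero on $\CB(\pi^n\CO_b)$ for some branch $b$ at $v$, and put $n_v=0$ if there is none. The set of $v$ with $n_v>0$ is finite and nonempty.

Choose a common ancestor $v_0$ of this set. The translates of $\xi$ under the pro-$p$ group $N_{v_0}$ generate a finite $p$-group. Replace $\xi$ by a nonzero invariant element of it. Then $\xi$ is invariant under $N_v$ whenever $n_v>0$.

\smallskip\emph{Step 1: leading terms.}
Let $v,v'$ be adjacent, with branches $b,b'$ and parameters $t,t'$. If $n\geqslant1$ and $n+j\geqslant1$, then $\pi^nt^j=\pi^{n+j}t'^{-j}$ lies in $\pi\wh\CO_e$. So (P3) gives
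\begin{equation}\label{eq:rel}
\xi_b([\pi^nt^ja])=-\xi_{b'}([\pi^{n+j}t'^{-j}a]).
\end{equation}
Suppose $n_v>0$. On the $n_v$-th graded pieces, the $\xi_b$ at $v$ define a nonzero character of $\bigoplus_b\Lie B\otimes k((t))$. It kills $\Lie B\otimes t^jk[[t]]$ for $j$ large by (P3), and it kills the functions on $\mathfrak U_{v,k}$ by (P2). By Serre duality there is a unique nonzero form $\omega_v\in(\Lie B)^*\otimes\Omega^1(\mathfrak U_{v,k})$ such that
$$\xi_b([\pi^{n_v}ua])=\tfrac1p{\rm Tr}_{k/\BF_p}{\rm Res}_b\big(u\,\langle\omega_v,a\rangle\big)\qquad(u\in\CO_b).$$
Taking $n=n_v$ and $j=-\ord_b\omega_v$ in \eqref{eq:rel}, we find
\begin{equation}\label{eq:ineq}
n_{v'}\geqslant n_v-\ord_b\omega_v .
\end{equation}
(This is trivial when the right side is $\leqslant0$.) Since $\omega_v$ is $N_v$-invariant, it is a finite sum $\sum_i c_i\,y^i\,dy/y$ with $c_i\in(\Lie B)^*$.

\smallskip\emph{Step 2: choice of a vertex.}
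Consider the vertices with $n_v>0$ and $\ord_\infty\omega_v>-(q+1)$. By \eqref{eq:ineq} they include any vertex where $n_v$ is maximal. Choose one such vertex $v$ which has no other among its descendants. By \eqref{eq:ineq}, every proper descendant $w$ of $v$ satisfies
\begin{equation}\label{eq:drop}
n_w>0\ \Longrightarrow\ n_{{\rm parent}(w)}\geqslant n_w+q+1 .
\end{equation}
Let $i$ be the least index with $c_i\neq0$ in $\omega_v$. By \eqref{eq:ord} we have $i\leqslant q$. Let $v'$ be a child of $v$ and $b$ the branch at $v$ leading to it, so that $\ord_b\omega_v=i$. If $n_v>i$, then \eqref{eq:ineq} gives $n_{v'}>0$ and $n_v\leqslant n_{v'}+q$, which contradicts \eqref{eq:drop}. Hence
$$1\leqslant n_v\leqslant i\leqslant q .$$
By \eqref{eq:drop} again, $n_w=0$ for all proper descendants $w$ of $v$.

\smallskip\emph{Step 3: the action of $A$.}
Choose an eigenvector $a\in\Lie B$, with character $\chi$, such that $\xi_b([\pi^{n_v}y^{-i}a])\ne0$. Since $\xi$ is $A$-invariant, $A$ acts trivially on the line $k\,\pi^{n_v}y^{-i}a$. This means that
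$$\chi_v^{\,n_v-i}\,\chi_{v'}^{\,n_v}\,\chi=1 .$$
By (b), $\chi$ is a power of $\chi_v$ or of $\chi_{v'}$. As $\chi_{v'}^{n_v}\neq1$, it is a power of $\chi_{v'}$. Then $n_v\equiv i\pmod{q+1}$, so $n_v=i$. For the element $h$ of Lemma \ref{lem:local} we now get $\xi(\ob(h))=\xi_b([\pi^iy^{-i}a])\neq0$, a contradiction.
\end{proof}

\subsection{End of the proof and corollaries}
\subsubsection{Comparison with \'etale cohomology}

\begin{proof}[Proof of Theorem \ref{thm:seq}]
By Proposition \ref{prop:surj} and \eqref{eq:log}, it remains to identify $(\ker\ob)^A[\frac1p]$ with the first term.

A $\mu_{p^j}$-torsor is a line bundle with a trivialization of its $p^j$-th power. Zariski locally on $\fX_{\CO_C}$, a line bundle on the generic fibre is trivial, and an invertible function on the generic fibre is the product of a constant, an integral unit and (near a node) a power of $t$. So a $\mu_{p^j}$-torsor on $\Sigma_C$ extends to a flat torsor on $\fX_{\CO_C}$ if and only if its residues at the nodes vanish, and the extension is unique. The group $\mu$ acts trivially on residues. Therefore every cuspidal class extends, and reduction modulo $\pi$ defines a continuous $\BG^0$-equivariant map
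$$\red\colon H^1_\et(\Sigma_C,\Zp(1))^{\rm cusp}\to H^1_{\rm fl}(\fX_{\CO_C/\pi},\Zp(1))=\prod_vT_pJ_v(\CO_C/\pi).$$
It is injective. Indeed, a lift of the trivial torsor is the Kummer torsor of a global section of $1+\pi\CO$, and such a section is constant.

Put $P_v=T_pJ_v(\CO_C/\pi)[\frac1p]$. By \cite[Th.~A]{SW} we have $P_v=(B^+_{\rm cris}\otimes H^1_{\rm cris}(C_v))^{\varphi=p}$. Since $W$ is a crystalline representation of $\sG_K$,
\begin{equation}\label{eq:font}
\Hom_{\sG_K}(W,P_v)=\Hom_\varphi\big(D_{\rm cris}(W(-1)),H^1_{\rm cris}(C_v)[\tfrac1p]\big)=\Hom(\wh J_v,B)[\tfrac1p].
\end{equation}
Here $h_v$ corresponds to $x\mapsto x\circ h_v$, where $x\in T=T_p(\CB^\vee)$ is viewed as a map $\CB_{\CO_C}\to\mu_{p^\infty}$. The module $\Hom_{\sG_K}(T,T_pJ_v(\CO_C/\pi))$ is $p$-adically separated, so it is a lattice in \eqref{eq:font}. The index of $\Hom(\wh J_v,B)$ in it is therefore finite, and independent of $v$ since the $C_v$ are isomorphic.

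Let $h\in(\ker\ob)^A$ and let $\CP$ lift $\CP_h$. Then $x\mapsto x_*\CP$ is a map from $T$ to the flat $\Zp(1)$-cohomology of $\fX_{\CO_C}$, with reduction $x\mapsto x\circ h$. Reduction is injective, so this map is $\BH$-equivariant. It takes cuspidal values because $T^\mu=0$, by (b).

Conversely, let $\phi\colon T\to H^1_\et(\Sigma_C,\Zp(1))$ be $\BH$-equivariant. After multiplying $\phi$ by a fixed power of $p$, there is a unique $h\in\CH^A$ with $\red(\phi(x))=x\circ h$. Each $x_*\CP_h$ lifts to $\fX_{\CO_C}$, so $x_*\ob(h)=0$. Taking logarithms, we see that the differential $dx\in(\Lie\CB)^*\otimes C$ kills the image of $\ob(h)$ in $\Lie\CB\otimes H^1(\fX_{\CO_C},\CO)[\frac1p]$. These differentials span $(\Lie\CB)^*\otimes C$ by \cite{Tate}. Moreover $H^1(\fX,\CO)$ injects into $H^1(\fX_{\CO_C},\CO)$, since $\CO_K$ is a direct factor of $\CO_C$. By \eqref{eq:log}, $\ob(h)$ is torsion. The two constructions are inverse to each other after inverting $p$.
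\end{proof}

\subsubsection{Smooth vectors}
Let $\Omega^{\rm cusp}$ be the cuspidal part of $\Omega^1(\Sigma_K)$, and let $\|\cdot\|_v$ be the norm on forms defined by $\mathfrak U_v$. Let $\Omega_0\subset\Omega^{\rm cusp}$ be the Banach space of forms with $\|\omega\|_v\to0$ as $v\to\infty$. Serre duality identifies $\Omega_0$ with the continuous dual of $H^1(\fX,\CO)^{\rm cusp}[\frac1p]$: by d\'evissage, this reduces to the duality between $\bigoplus_vH^0(C_v,\Omega^1)$ and $\prod_vH^1(C_v,\CO)$.

\begin{lemm}\label{lem:h1}
For every compact open subgroup $Q\subset\SL_2(F)$, one has $H^0(Q,\Omega_0)=H^1_{\rm cont}(Q,\Omega_0)=0$.
\end{lemm}
\begin{proof}
Write forms as $g\,dz$. The Lie algebra $\mathfrak g=\mathfrak{sl}_2(F)$ has the $F$-basis $\partial,z\partial,z^2\partial$, and $u\partial$ acts by $g\mapsto(ug)'$. As in \cite{DLB}, the basic fact is that $\partial$ is injective on cuspidal forms over any connected $\mu$-stable open set. This gives the vanishing of $H^0$.

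Let $c\colon Q\to\Omega_0$ be a continuous cocycle. On the forms over a $Q$-stable affinoid, $Q$ acts continuously for the operator norm. The same holds for the extension defined by $c$, which is therefore locally $\Qp$-analytic. So $c$ has a derivative $\dot c\colon\mathfrak g\to\Omega^{\rm cusp}$, a $\Qp$-linear cocycle. For $\lambda\in F$, the cocycle relation shows that $X\mapsto\dot c(\lambda X)-\lambda\dot c(X)$ is $\mathfrak g$-equivariant. Its value at $\partial$ is killed by $\partial$, hence is zero. As $\mathfrak g$ is simple, $\dot c$ is $F$-linear.

Subtract from $c$ the coboundary of $\omega=\dot c(z\partial)-z\dot c(\partial)\in\Omega^{\rm cusp}$. The new cocycle $c_1$ satisfies $\dot c_1(z\partial)=z\dot c_1(\partial)$. The relation $[\partial,z\partial]=\partial$ gives $\dot c_1(\partial)=0$. The relation $[\partial,z^2\partial]=2z\partial$ then gives $\partial\,\dot c_1(z^2\partial)=0$, so $\dot c_1=0$. On each large affinoid, $c_1$ thus vanishes on an open normal subgroup and takes values in the invariants of that subgroup, which are zero. Hence $c(g)=(g-1)\omega$.

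It remains to show that $\omega\in\Omega_0$. Let $v$ be one of two adjacent standard vertices. On the Fr\'echet space of cuspidal forms over the open star of $v$, the operator $\partial$ is injective with finite-dimensional cokernel. By the open mapping theorem there is an affinoid $Z$ over this star such that $\|\cdot\|_v\leqslant C_1\|\partial(\cdot)\|_Z$. For a fixed $\nu\in N\setminus\{1\}$ close to $1$, the operator $\partial$ is a multiple of $\log\nu$ on $Z$. Hence
$$\|\omega_1\|_v\leqslant C_2\max_{{\rm dist}(w,v)\leqslant1}\|(\nu-1)\omega_1\|_w\qquad(\omega_1\in\Omega^{\rm cusp}).$$
By the Cartan decomposition, all but finitely many vertices are of the form $gv$ with $g\nu g^{-1}\in Q$. For these, $\|\omega\|_{gv}\leqslant C_2\max_{{\rm dist}(w,gv)\leqslant1}\|c(g\nu g^{-1})\|_w$. This tends to $0$ because $c(Q)$ is compact in $\Omega_0$.
\end{proof}

\begin{coro}\label{cor:sm}
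In Theorem \ref{thm:seq}, the space of $Q$-invariant continuous linear forms on the first term is the dual of $\big(\prod_v\Hom_\BH(W,P_v)\big)^Q$.
\end{coro}
\begin{proof}
Since $(\Lie\CB)^\mu=0$, the dual of the third term is a direct factor of a finite sum of copies of $\Omega_0$. By Lemma \ref{lem:h1}, the first two terms have the same $Q$-invariant forms. By \eqref{eq:font}, the dual of the second term is the completed sum of the $\Hom_\BH(W,P_v)^*$. For $v$ far from the base vertex, $Q$ contains a subgroup acting on $C_v$ as a conjugate of the group of translations. The quotient curve has genus $0$, so an invariant form has no component at $v$. Thus invariant forms have finite support, which gives the result.
\end{proof}

\section{Factorization of the \'etale cohomology}

In \S\ref{ss:per} the type $M$ has arbitrary level $n$. From \S\ref{ss:pi} on it has level $1$.

\subsection{Schottky quotients}\label{ss:per}
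\subsubsection{Density of $\Gamma$-finite vectors}
Call a compact $\CO_L[\Gamma]$-module \emph{cofree} if it is isomorphic to $\Map(\Gamma,\CO_L)^a$ with the product topology. Call it \emph{copresented} if it is the kernel of a continuous equivariant map between cofree modules. The kernel of a continuous equivariant map between copresented modules is copresented.

The next lemma is a $p$-adic lift of the linear analogue of M.~Hall's theorem on free groups (cf.\ \cite{Lew,RR}). We use two facts on the group algebra $\Lambda=k_L[\Gamma]$ over the residue field of $L$. Submodules of free modules are free, of well-defined rank \cite{Lew}. For each $b$, the $b$-generated submodules of a free module satisfy the ascending chain condition \cite[\S2.2]{Cohn}.

\begin{lemm}\label{lem:hall}
Let $S$ be copresented. A continuous linear form $S\to L$ which vanishes on all $\Gamma$-stable submodules of finite rank is zero.
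\end{lemm}
\begin{proof}
Let $R$ be the $p$-adic completion of $\CO_L[\Gamma]$. The continuous $\CO_L$-dual of $S$ is $E=R^a/I$, where $I$ is the smallest closed saturated submodule containing some $b$-generated submodule $I_0$.

\emph{A presentation of $E$.} Among the $b$-generated modules $I_1$ with $I_0\subset I_1\subset I$, choose one whose image $\bar I_1\subset\Lambda^a$ is maximal. Since $\bar I_1$ is free and $\GL_b(R)\to\GL_b(\Lambda)$ is onto, we can choose generators $x_1,\dots,x_b$ of $I_1$ such that $\bar x_1,\dots,\bar x_s$ is a basis of $\bar I_1$. Let $I_2$ be generated by $x_1,\dots,x_s$. It is closed and saturated. For $j>s$, write $x_j=u+\varpi_Lx_j'$ with $u\in I_2$. By maximality $\bar x_j'\in\bar I_1$, so we can repeat the process. This gives $x_j\in I_2$, and so $I=I_2$. We obtain a resolution $0\to R^s\to R^a\to E\to0$ which stays exact modulo $\varpi_L$. In particular $\bar E=E/\varpi_L$ is finitely presented over $\Lambda$.

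\emph{A finite quotient of $\bar E$.} Let $x\in E$ with $\bar x\neq0$. Let $(\gamma_i)$ be a basis of $\Gamma$. Let $Z\subset\bar E$ be spanned by the images of the generators under a ball of $\Gamma$, large enough to involve $\bar x$ and all the relations. Put $Z_i=Z\cap\gamma_i^{-1}Z$. Then $\bar E$ is the cokernel of
\begin{equation}\label{eq:res}
\bigoplus_i\Lambda\otimes Z_i\to\Lambda\otimes Z,\qquad 1\otimes u\mapsto\gamma_i\otimes u-1\otimes\gamma_iu .
\end{equation}
Extend each $\gamma_i\colon Z_i\to Z$ to an automorphism of $Z$. This makes $Z$ a representation $\bar r$ of $\Gamma$, and gives a map $\bar\phi\colon\bar E\to\bar r$ which is the identity on $Z$. The map \eqref{eq:res} is the restriction of the standard resolution $\bigoplus_i\Lambda\otimes Z\hookrightarrow\Lambda\otimes Z$ of $\bar r$ to a direct factor. Therefore $\bar\phi^*\colon\Ext^1_\Lambda(\bar r,\bar r)\to\Ext^1_\Lambda(\bar E,\bar r)$ is surjective.

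\emph{Lifting.} Suppose that $(\bar r,\bar\phi)$ has been lifted modulo $\varpi_L^j$. Lift the matrices of the $\gamma_i$ and the images of the $a$ generators modulo $\varpi_L^{j+1}$. The values of the $s$ relations define an obstruction in $\Ext^1_\Lambda(\bar E,\bar r)$. Changing the lifted matrices changes it by an arbitrary element of the image of $\bar\phi^*$, so it can be made to vanish. In the limit we obtain a representation $r$, free of finite rank over $\CO_L$, and a map $\phi\colon E\to r$ with $\phi(x)\neq0$. The form $x$ does not vanish on the image of the dual of $r$ in $S$.
\end{proof}

\begin{lemm}\label{lem:cop}
For every finite-dimensional $L$-representation $V$ of $\sG_F$, one has $S(V)=S^+[\frac1p]$ with $S^+$ copresented.
\end{lemm}
\begin{proof}
Since $\Gamma$ is cocompact, $G$-bounded and $\Gamma$-bounded vectors coincide. By (R2) and (R3), $S(V)$ is the space of bounded vectors in the kernel of a continuous equivariant map
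$$(E_1\otimes\LL_M')\oplus\big(E_2\otimes_{F\otimes L}\Omega^1(Y^n)[M]\big)\to E_3\otimes\LL_M' .$$
Here $E_1,E_2,E_3$ are the finite-dimensional spaces of $\sG_F$-maps from $V$ to $X(M)$, $C\otimes L$ and $C\otimes_FM_{\rm dR}$. Being compactly induced, $\LL_M$ is free of finite rank over $L[\Gamma]$. So the bounded vectors of $\LL_M'$ have a cofree lattice.

Let $\fY$ be a $\Gamma$-equivariant semistable model of $Y^n$ over a finite extension of $F$, dominating the standard model of $\Omega$ \cite{CDN1,CDN2}. The bounded forms on its generic fibre have the lattice $H^0(\fY,\omega_\fY)$, and it suffices to show that this lattice is copresented after tensoring with $\CO_L$. Let $Z$ be a $\Gamma$-stable relative effective divisor in the smooth locus which meets every component. On the special fibre, $H^1(\omega(Z))$ vanishes, and $H^0(\omega(Z))$ is an extension of a product over the nodes by a product over the components. The group $\Gamma$ permutes both sets freely, with finitely many orbits. Hence $H^0(\fY,\omega_\fY(Z))$ is cofree. So is the module of polar parts along $Z$, and $H^0(\fY,\omega_\fY)$ is the kernel of the map from the first module to the second.
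\end{proof}

In particular $S(V)$ has a compact lattice, which can be taken $G$-stable because $\Gamma$ is cocompact. We define $\Pi(V)$ as the space of continuous $L$-valued linear forms on it. It is a unitary Banach representation of $G$, and $\Pi(V)'=S(V)$.

\subsubsection{The necessary condition}

\begin{proof}[Proof of Theorem \ref{thm:C}]
For a finite-dimensional unitary representation $r$ of $\Gamma$, put
$$\Phi(r)=\Hom_\Gamma(r,H_M)=\Hom_\Gamma(r,H_M^\pet)=H^1_\et(\Gamma\backslash Y^n_C,r^*(1))[M].$$
The last equality comes from the Hochschild--Serre spectral sequence, since $H^0(Y^n_C,\Qp)[M]=0$. Thus $\Phi(r)$ is finite-dimensional.

We show that $\Phi(r)\in\sC_M$. The spaces $U_r=\Hom_\Gamma(r,\LL_M')$ and $\Fil_r=\Hom_\Gamma(r,\Omega^1(Y^n)[M])$ are finite-dimensional. By (R2), $\Phi(r)$ is the fibre product of $X(M)\otimes U_r$ and $C\otimes_F\Fil_r$ over $C\otimes_FM_{\rm dR}\otimes U_r$. As it contains no $C$-line, $\Fil_r$ injects into $M_{\rm dR}\otimes U_r$. So $\Phi(r)(-1)=V_{\rm st}(D_r)$ for the filtered module $D_r=(M\otimes U_r,\Fil_r)$. When $V_{\rm st}(D_r)$ is finite-dimensional, the Harder--Narasimhan slopes of $D_r$ are $\leqslant0$, and $V_{\rm st}(D_r)$ is the representation attached to the weakly admissible subobject of slope $0$ (\cite[\S4]{CF}, \cite[\S10.5]{FF}). The module underlying this subobject is contained in $M\otimes U_r$, so it is a multiple of $M$.

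Now let $V\subset H_M$, and let $x\in V$ be killed by all $\Gamma$-finite elements of $S(V)$. Apply Lemmas \ref{lem:hall} and \ref{lem:cop} to the forms $\phi\mapsto\ell(\phi(x))$, where $\ell$ is a continuous linear form on $H_M^\pet$. We find that $x$ is killed by every element of $S(V)$, including the inclusion, so $x=0$. Hence finitely many $\Gamma$-finite elements have no common kernel. They generate a unitary representation $r\subset S(V)$, and $V$ embeds in $\Phi(r)$.
\end{proof}

\subsection{The functor $\Pi$}\label{ss:pi}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $V\in\sC_M$, put $U=U_V$, and view $W=V\otimes_L\JL_M$ as a $\Qp$-representation of $\BG$. The trace of $L/\Qp$ and Frobenius reciprocity give
$$S(V)=\Hom_{\BG^0}\big(W,H^1_\et(\Sigma_C,\Qp(1))\big).$$

\emph{The group $\CB$.} The dual graph of $\fX$ is a tree on which $\mu$ acts trivially. So the cuspidal part of $H^1_{\rm HK}(\Sigma_C)$ is $\prod_v\breve{\mathbb Q}_p\otimes H^1_{\rm cris}(C_v)$. By (R1), $M\otimes\JL_M$ embeds in a product of such modules, compatibly with $\varphi$ and $\BH$. It follows that $W$ is crystalline over $K$, that $\varphi^{2f}=-q$ on $D_{\rm cris}(W(-1))$, and that $A$ acts on this module through nontrivial powers of $\chi_0$ and of $\chi_1$. By \cite[Cor.~2.2.6]{Kis} and \cite{Tate}, an $\BH$-stable lattice of $W$ is $T_p(\CB^\vee)$ for a $p$-divisible group $\CB$ over $\CO_K$ with a semilinear action of $A$. Conditions (a) and (b) are stable under duality, so $\CB$ is adapted.

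\emph{Exactness.} The second term in Theorem \ref{thm:seq} is exact in $W$, because the groups $B$ satisfying (a) form a semisimple category up to isogeny. The third term is exact in $W$ by the Hodge--Tate decomposition. By the snake lemma, so is the first. Averaging over $\BG^0/\BH$ makes $S(V)$ a functorial direct factor of the first term. Therefore $S$, and with it $\Pi$, is exact on $\sC_M$.

\emph{Proof of {\rm(1)}.} The averaging commutes with $\red$ and with $\SL_2(F)$. By \eqref{eq:font} and (R1),
$$\prod_v\Hom_{\BG^0}(W,P_v)=\Hom_{\varphi,\BG}\big(M\otimes U\otimes\JL_M,H^1_{\rm HK}(Y^1_C)\big)=U^*\otimes\LL_M' .$$
So Corollary \ref{cor:sm} gives, for every compact open subgroup $Q\subset\SL_2(F)$,
\begin{equation}\label{eq:dim}
\dim_L\Pi(V)^Q=\dim_LU\cdot\dim_L\LL_M^Q<\infty .
\end{equation}
In particular $S(V)$ is infinite-dimensional for every nonzero $V\in\sC_M$. Hence the socle of any $V\in\sC_M$ embeds in $H_M$. By exactness this embedding extends to $V$, and the extension is injective. The converse is Theorem \ref{thm:C}.

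\emph{Proof of {\rm(3)}.} The transpose of \eqref{eq:inj} is a $G$-map $\LL_M\otimes U\to\Pi(V)$ with dense image. Its kernel is $\LL_M\otimes U_1$ for some $U_1\subset U$. By (1) and Theorem \ref{thm:C}, there is a $\Gamma$-map $r\to S(V)$ such that $V\to\Phi(r)$ is injective. The induced map $U\to U_r$ is then injective, and it kills $U_1$. So $U_1=0$. By \eqref{eq:dim}, $\LL_M\otimes U$ contains all the smooth vectors of $\Pi(V)$.

\emph{Full faithfulness.} Faithfulness follows from (3). Let $\beta\colon\Pi(V_1)\to\Pi(V_2)$ be a continuous $G$-map. By (3) it is determined by a linear map $u\colon U_{V_1}\to U_{V_2}$. Choose $r\to S(V_2)$ such that $V_2\to\Phi(r)$ is injective. Composing with the transpose of $\beta$ gives a $\sG_F$-map $V_1\to\Phi(r)$, which induces $U_{V_1}\xrightarrow{u}U_{V_2}\hookrightarrow U_r$. So the map $V_1\to\Phi(r)/V_2$ vanishes on $D_{\rm pst}$, and is zero. We obtain a map $V_1\to V_2$ which induces $u$, and therefore $\beta$.
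\end{proof}

\subsection{Noncommutative Kisin rings}\label{ss:nc}
Let $V\in\sC_M$ be absolutely irreducible, and let $\sC_V\subset\sC_M$ consist of the successive extensions of $V$ by itself. Let $\rho_V$ be the pro-projective cover of $V$ in $\sC_V$, and $R_V$ the opposite of its endomorphism ring. By Gabriel's theory \cite{Gab}, $R_V$ is a pseudocompact local ring with residue field $L$. The functors $\rho_V\otimes_{R_V}-$ and $\Hom(\rho_V,-)$ are inverse equivalences between discrete $R_V$-modules of finite length and $\sC_V$. In particular $\rho_V$ is free of rank $2m$ over $R_V$.

\begin{proof}[Proof of Theorem \ref{thm:B}]
Choose bases of the $M_\sigma$. An object $(U,\Fil_\sigma)$ is then a representation of the quiver with one sink and $d$ sources, each joined to the sink by two arrows. By \eqref{eq:wa}, $\sC_M$ is a full abelian subcategory of the representations of this quiver, stable under extensions. The category of quiver representations is hereditary, so $\Ext^1(V,-)$ is right exact on $\sC_V$. Hence $R_V$ has no relations: it is the free power series algebra in $e=\dim\Ext^1_{\sC_M}(V,V)$ variables. The Euler form of the quiver gives
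$$1-e=m^2+\sum_\sigma d_\sigma^2-2m\sum_\sigma d_\sigma .$$

By Theorem \ref{thm:C}, $H_M[V^\infty]$ is a filtered union of objects of $\sC_V$. So it equals $\rho_V\otimes_{R_V}\varinjlim_jS(\rho_V/\mathfrak m^j)$, which is $\rho_V\otimes_{R_V}\Pi(\rho_V)^\sharp$. Since $S$ is exact, $\Pi(\rho_V)^\sharp$ is an injective discrete $R_V$-module. Its socle is $\Pi(V)'$, and $\check R_V$ is the injective hull of $L$. This proves the last assertion.
\end{proof}

\begin{coro}
If $F\neq\Qp$, then $H_M$ contains absolutely irreducible representations of every even dimension. It also contains a representation of dimension $2$ with weights $(0,0)$ at one embedding and $(1,1)$ at another.
\end{coro}
\begin{proof}
Take for $\Fil_\sigma\subset U\oplus U$ the graph of an endomorphism $\mathcal L_\sigma$ of $U$. Then \eqref{eq:wa} holds, with equality exactly when $U_1$ is stable under all the $\mathcal L_\sigma$. Since $d\geqslant2$, these can be chosen to generate ${\rm End}(U)$. For the second assertion take $U=L$, with $\Fil_\sigma=M_\sigma$ at one embedding, $\Fil_\sigma=0$ at another, and lines elsewhere. Apply Theorem \ref{thm:A}.
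\end{proof}

\begin{rema}\
\begin{itemize}
\item For $d=1$ the absolutely irreducible objects of $\sC_M$ have dimension $2$, since a square pencil of matrices has an eigenvector. So Theorem \ref{thm:C} shows, without the $p$-adic Langlands correspondence, that no absolutely irreducible representation of dimension $\geqslant3$ occurs in the tower over $\Qp$. This is part of \cite[Th.~0.2]{CDN1}.
\item For non-isomorphic $V_1,V_2\in\sC_M$ of dimension $2$ with regular weights, the Euler form gives $\dim\Ext^1_{\sC_M}(V_1,V_2)=d-1$. All these extensions occur in $H_M$. So for $F\neq\Qp$ the Galois-finite part of $H_M$ is not the direct sum of the $H_M[V^\infty]$.
\end{itemize}
\end{rema}

\end{document}
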